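\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3.7cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\That}{\widehat{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\uZ}{\underline{\Z}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\HMod}{\mathrm{HMod}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Tw}{\mathrm{Tw}}
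\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Conf}{\mathrm{Conf}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Homology of $\Out(F_g)$ and handlebodies]{Lifting the homology of $\Out(F_g)$ to the handlebody group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the cohomology of $\Out(F_g)$, with coefficients in any rational representation, injects into the cohomology of the handlebody group, and that this fails with integer coefficients for every $g\geq 3$. This answers a question of Andrew--Hensel--Hughes--Wade. For arbitrary coefficients the kernel has no $p$-torsion below degree $p$, and this bound is sharp when $g>p$. The proof shrinks the Hainaut--Petersen classifying space onto a logarithmic stack over $\Q$, solving a problem of Petersen, and then uses the Galois action.
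\end{abstract}

\maketitle

\section{Introduction}

\subsection{The handlebody group and automorphisms of free groups}

Fix an oriented handlebody $V_g$ of genus $g\geq 2$, with boundary $\Sigma_g$, and identify $\pi_1(V_g)$ with the free group $F_g$. Put
\[ \Mod_g := \pi_0\Diff^+(\Sigma_g), \qquad \HMod_g := \pi_0\Diff^+(V_g). \]
The second group, the \emph{handlebody group}, is a subgroup of the first. Its action on $\pi_1(V_g)$ gives a short exact sequence
\[ 1\to \Tw_g \to \HMod_g \xrightarrow{\ \pi\ } \Out(F_g)\to 1, \]
whose kernel is called the \emph{twist group}.

This paper concerns the effect of $\pi$ on homology and cohomology. Our main results are Theorems \ref{mainthm} and \ref{sharp}. We come to them after describing the question and the source of the method. Here are some basic features of the two groups:

\begin{table}[h]
\begin{tabular}{l|l|l}
 & $\HMod_g$ & $\Out(F_g)$ \\ \hline
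$\vcd$ & $4g-5$ & $2g-3$ \\
$\chi^{\mathrm{orb}}$ & $0$ & negative \\
classifies & smooth bundles of handlebodies & fibrations of graphs
\end{tabular}
\end{table}

\begin{enumerate}
\item The virtual cohomological dimensions were found by Hirose \cite{hirose} and by Culler--Vogtmann \cite{cv}.
\item The statements about orbifold Euler characteristics are due to Hirose \cite{hirose} and to Borinsky--Vogtmann \cite{bv1}.
\item The components of $\Diff^+(V_g)$ are contractible (see \cite[\S1.1]{hp}), and so are the components of the monoid of self-equivalences of a wedge of $g$ circles. On classifying spaces, $\pi$ therefore sends a smooth bundle of handlebodies to its fiber homotopy type.
\end{enumerate}

Further background can be found in \cite{hensel,ahhw}.

\subsection{Pulling back cohomology classes}

When $g=2$ the map $\pi$ has a section. Indeed $\Out(F_2)=\GL_2(\Z)$ acts on the real blow-up of a torus at the origin, and on an interval through the determinant, and the product of these two spaces is $V_2$. For $g\geq 4$, Hensel has shown that there is no section even over a subgroup of finite index; see \cite{hensel,ahhw}. The usual transfer maps are not available either, since the twist group is not finitely generated \cite{mccullough}.

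There is a great deal of cohomology at stake. The total dimension of $H^\bullet(\Out(F_g),\Q)$ grows faster than exponentially \cite{bv2}, although very few classes are known explicitly. The closest earlier results on its relation to handlebodies are the following. Giansiracusa \cite{giansiracusa} described the real homology of $\HMod_g$ by a graph complex, using the formality of the cyclic operad of framed little disks \cite{gs}. Borinsky--Br\"uck--Willwacher \cite[Corollary 1.8]{bbw} found that one graded piece of the resulting cohomology is abstractly isomorphic to the cohomology of $\Out(F_g)$. This prompted Andrew--Hensel--Hughes--Wade \cite{ahhw} to ask:

\begin{question}\label{q}
Is $\pi^\ast : H^\bullet(\Out(F_g))\to H^\bullet(\HMod_g)$ injective?
\end{question}

The question arose in characteristic zero, but it makes sense for every coefficient module, and we treat it in that generality.

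\subsection{Short geodesics and rational curves}

A \emph{simple system} is a collection of disjoint, essential, pairwise non-isotopic simple closed curves on $\Sigma_g$ which bound disks in $V_g$ and cut $\Sigma_g$ into planar pieces. For $0<\varepsilon<\log(3+2\sqrt2)$, let $\cH^\varepsilon$ be the open subset of the Teichm\"uller space $T_g$ on which the simple closed geodesics of length $<\varepsilon$ form a simple system. Our starting point is \cite[Theorem 1.4]{hp}, in the form recorded in \cite{pw,ahhw}.

\begin{thm}[Hainaut--Petersen]\label{hpthm}
The space $\cH^\varepsilon$ is contractible. Thus the open substack $[\cH^\varepsilon/\HMod_g]$ of $\M_g$ is a classifying space for $\HMod_g$.
\end{thm}

Hainaut and Petersen placed $B\HMod_g$ inside $\M_g$ in order to give it the top weight classes of Chan--Galatius--Payne \cite{cgp}. We use the same idea to give it something else that $\M_g$ possesses, namely Galois symmetry. The condition defining $\cH^\varepsilon$ is transcendental, but it becomes algebraic as $\varepsilon\to0$. Let $\cZ_g\subset\Mbar_g$ be the reduced closed substack, over $\Q$, of stable curves all of whose components have geometric genus zero. Give $\cZ_g$ the logarithmic structure pulled back from the pair $(\Mbar_g,\partial\Mbar_g)$.

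\begin{thm}\label{logthm}
The Kato--Nakayama space $\cZ_g^{\log}$ is a classifying space for $\HMod_g$, in the sense of topological stacks.
\end{thm}

Finding such a logarithmic stack is a problem of Petersen, also recorded in \cite{ahhw}.

The closed strata of $\cZ_g^{\log}$ are indexed by graphs, and replacing each of them by a point produces $B\Out(F_g)$. The Galois group acts on the degree $j$ homology of a stratum by the $j$th power of the cyclotomic character, so it can be used to separate degree zero from the rest. The cost of doing so integrally is measured by the following numbers. Let $w_j$ be the largest integer $m$ such that $q^j\equiv1 \pmod m$ for all $q$ prime to $m$. Then
\[ w_1,w_2,w_3,w_4,w_5,w_6,\ldots = 2,\,24,\,2,\,240,\,2,\,504,\ldots, \]
and a prime $p$ divides $w_j$ if and only if $p-1$ divides $j$.

\begin{thm}\label{mainthm}
Let $g\geq3$ and let $M$ be any $\Out(F_g)$-module. Consider
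\[ \pi^\ast : H^k(\Out(F_g),M)\to H^k(\HMod_g,M),\quad \pi_\ast : H_k(\HMod_g,M)\to H_k(\Out(F_g),M). \]
\begin{enumerate}[(i)]
\item The kernel of $\pi^\ast$ and the cokernel of $\pi_\ast$ are annihilated by $w_1w_2\cdots w_{k-1}$. In particular, they have no $p$-torsion if $k<p$.
\item There is a positive integer $N_g$, depending only on $g$ and having no prime factor larger than $2g-3$, and there are maps $\pi_!$ and $\pi^!$ in the opposite directions, natural in $M$, such that $\pi_!\pi^\ast=N_g$ and $\pi_\ast\pi^!=N_g$.
\end{enumerate}
\end{thm}

So Question \ref{q} has a positive answer for every rational representation, of finite or infinite dimension. Integrally the answer is negative, and the bound $k<p$ cannot be improved.

\begin{thm}\label{sharp}
Let $p$ be a prime and let $g>p$.
\begin{enumerate}[(i)]
\item There is an $\F_p[\Out(F_g)]$-module $M$ for which $\pi^\ast$ is not injective in degree $p$.
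\item The map $\pi^\ast$ is injective neither on $H^\bullet(\Out(F_g),\F_p)$ nor on $H^\bullet(\Out(F_g),\Z)$.
\end{enumerate}
\end{thm}

We give three consequences of Theorem \ref{mainthm}, for $g\geq 3$. The first says that a family of graphs can be thickened to a family of $3$-manifolds after a change of base.

\begin{cor}\label{thicken}
Let $E\to B$ be a fibration over a closed connected oriented smooth manifold, with fibers homotopy equivalent to a wedge of $g$ circles. There is a map $B'\to B$ of nonzero degree from another such manifold, such that the pullback of $E$ is fiber homotopy equivalent to a smooth $V_g$-bundle.
\end{cor}

\begin{cor}\label{highdim}
Let $n\geq3$, and let $W$ be the connected sum of $g$ copies of $S^1\times S^{n-1}$. Then $H^\bullet(\Out(F_g),\Q)\to H^\bullet(B\Diff(W),\Q)$ is injective.
\end{cor}

\begin{cor}\label{torelli}
Let $\mathcal{HI}_g\subset\HMod_g$ be the subgroup acting trivially on $H_1(\Sigma_g,\Z)$. Then $H_k(\mathcal{HI}_g,\Q)$ is infinite-dimensional for some $k\leq 2g-4$. In particular, $\mathcal{HI}_3$ is not finitely presented.
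\end{cor}

\begin{rem}
For constant real coefficients, injectivity can probably also be obtained by following the map $\pi$ through the degeneration theorem of \cite{giansiracusa}. Real formality says nothing about torsion, however, and by Theorem \ref{sharp} the torsion behaves differently.
\end{rem}

\begin{rem}
Splitting a complex by an automorphism which acts by different scalars in different degrees is an old device of Deligne and Sullivan \cite{sullivan}. It was applied to little disks by Petersen \cite{petersen}, and with torsion coefficients by Cirici--Horel \cite{ch} and Boavida de Brito--Horel \cite{bh}. Section \ref{sec:galois} is a quantitative form of their argument. That handlebody groups should be motivic was pointed out in \cite[\S1.3]{hp}, on the basis of Vaintrob's logarithmic model of the framed little disks \cite{vaintrob}.
\end{rem}

\begin{rem}
For a prime with $g\leq p\leq 2g-3$, we do not determine whether the kernel of $\pi^\ast$ can have $p$-torsion in degrees $\geq p$. Section \ref{sec:remaining} records what we can prove about these primes.
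\end{rem}

From now on we write $G=\Out(F_g)$.

\section{The logarithmic model for handlebodies}

\subsection{The real blow-up of the boundary}

All logarithmic structures will be fine and saturated. If $S$ is a log scheme or log Deligne--Mumford stack of finite type over $\Q$, then $S^{\log}$ denotes the Kato--Nakayama space of its complexification \cite{kn}. It is proper over $S(\C)$. If the log structure of $S'$ is pulled back along a map $S'\to S$, then $(S')^{\log}=S'(\C)\times_{S(\C)}S^{\log}$. If $S$ is smooth and its log structure comes from a normal crossing divisor, then $S^{\log}$ is the real oriented blow-up along the divisor.

Hence $\Mbar_g^{\log}$ is a compact orbifold with corners whose interior is $\M_g$, and $\cZ_g^{\log}$ is the part of it lying over $\cZ_g$. The universal cover $\That$ of $\Mbar_g^{\log}$ is Harvey's bordification of $T_g$ \cite{harvey}. It is a manifold with corners, on which $\Mod_g$ acts properly and cocompactly. We fix an invariant triangulation in which all closed faces are subcomplexes.

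A point $x\in\That$ determines a stable curve $C_x$, together with a map $\Sigma_g\to C_x$ collapsing a multicurve to the nodes, up to isotopy. Each isotopy class $c$ of essential simple closed curves thus has a hyperbolic length $\ell_c(x)\in[0,\infty]$. We use two standard properties, for which see \cite[\S2.1 and the proof of Proposition 4.1]{hp}:
\begin{enumerate}[(a)]
\item The function $\ell_c$ is continuous. It vanishes exactly on the closed face where $c$ is collapsed.
\item Every point of $\That$ has a neighborhood on which only finitely many of the $\ell_c$ take a value $<\varepsilon$.
\end{enumerate}

Let $\widehat\cH^\varepsilon\subset\That$ be the open set where all curves of some simple system have length $<\varepsilon$. Let $\cH^0\subset\widehat\cH^\varepsilon$ be the subcomplex where all curves of some simple system have length zero. A curve disjoint from a simple system bounds a disk in $V_g$, so $\widehat\cH^\varepsilon\cap T_g=\cH^\varepsilon$.

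\begin{lem}\label{quotient}
We have $\cZ_g^{\log}=[\cH^0/\HMod_g]$. The action of $\HMod_g$ on $\cH^0$ is proper and cocompact, and the action of $\Tw_g$ is free.
\end{lem}

\begin{proof}
A multicurve with planar complementary pieces is a simple system for exactly one handlebody bounded by $\Sigma_g$. This handlebody is obtained by attaching thickened disks along the curves and filling the remaining spheres with balls. The group $\Mod_g$ permutes the handlebodies transitively, and the stabilizer of $V_g$ is $\HMod_g$. The preimage of $\cZ_g^{\log}$ in $\That$ is therefore the disjoint union of the translates of $\cH^0$, indexed by $\Mod_g/\HMod_g$. This proves everything except freeness.

For $x\in\cH^0$, the disks bounded by the collapsed curves give a homotopy equivalence from $V_g$ to the dual graph of $C_x$. The stabilizer of $x$ is a subgroup of $\mathrm{Aut}(C_x)$. It acts faithfully on the dual graph, because an automorphism of $\mathbf P^1$ with three fixed points is trivial. The automorphism group of a connected graph with all valences $\geq3$ injects into the outer automorphism group of its fundamental group. So $\pi$ is injective on the stabilizer of $x$.
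\end{proof}

\begin{lem}\label{basis}
Every $\HMod_g$-invariant open neighborhood $U$ of $\cH^0$ in $\That$ contains $\widehat\cH^\varepsilon$ for some $\varepsilon>0$.
\end{lem}

\begin{proof}
Otherwise there are points $x_n\notin U$ and simple systems $s_n$ whose curves have length $<1/n$ at $x_n$. Passing to a subsequence, we find $f_n\in\Mod_g$ such that $f_nx_n$ converges to a point $x$. By (b) we may assume that $f_ns_n$ is independent of $n$, and by (a) its curves have length zero at $x$. The element $f_1^{-1}f_n$ takes the simple system $s_n$ to the simple system $s_1$, so it lies in $\HMod_g$. The points $f_1^{-1}f_nx_n$ therefore lie outside $U$. But they converge to $f_1^{-1}x\in\cH^0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{logthm}]
The subcomplex $\cH^0$ has an invariant open regular neighborhood, which retracts onto it. By Lemma \ref{basis}, $\cH^0$ is then a retract of some $\widehat\cH^\varepsilon$. The latter is a manifold with corners whose interior is $\cH^\varepsilon$, so it is contractible by Theorem \ref{hpthm}. Hence $\cH^0$ is contractible, and Lemma \ref{quotient} finishes the proof.
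\end{proof}

\subsection{Strata and marked graphs}\label{subsec:strata}

Let $\J$ be a skeleton of the category of connected graphs of first Betti number $g$ with all valences $\geq3$. A morphism collapses a subforest and then applies an isomorphism. This is a finite category. A \emph{marking} of a graph is an isomorphism between its fundamental group and $F_g$, up to inner automorphisms. There is at most one morphism between two marked graphs which respects the markings. Isomorphism classes of marked graphs thus form a poset $P$ with an action of $G$, and the associated action category is equivalent to $\J$. The realization $|P|$ is the spine of Outer space. It is contractible of dimension $2g-3$ \cite{cv}.

For $\Gamma\in\J$, with vertices $v$ of valence $n(v)$, put
\[ S_\Gamma=\prod_{v}\Mbar_{0,n(v)}. \]
Give $S_\Gamma$ the log structure pulled back along the gluing map $S_\Gamma\to\Mbar_g$. A point of $S_\Gamma$ is a curve in $\cZ_g$ together with a morphism from its dual graph to $\Gamma$. A morphism $\Gamma'\to\Gamma$ gives a map $S_{\Gamma'}\to S_\Gamma$ and an identification of the glued families of curves, compatibly with composition. So $\Gamma\mapsto S_\Gamma$ is a functor from $\J$ to log schemes over $\Q$. We write $Y_\Gamma=S_\Gamma^{\log}$.

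Let $D(\J)$ be the derived category of functors from $\J$ to abelian groups, graded homologically. It contains the constant functor $\uZ$ and the diagram of singular chains
\[ C:\Gamma\longmapsto C_\bullet(Y_\Gamma,\Z). \]
Pulling a diagram $A$ back to $P$ and taking its homotopy colimit defines an exact functor
\[ L:D(\J)\to D(\Z G),\qquad LA=\hocolim_{P}A. \]
If the homology of $A$ lies in degrees $\geq k$, then so does that of $LA$. Since $|P|$ is contractible, $L\uZ\simeq\Z$.

Put $X=\cH^0/\Tw_g$. This is a $K(\Tw_g,1)$ with an action of $G$, and its homotopy quotient by $G$ is $B\HMod_g$.

\begin{prop}\label{descent}
There is an isomorphism $LC\simeq C_\bullet(X,\Z)$ in $D(\Z G)$, compatible with the augmentations to $\Z$. Consequently
\[ H^\bullet(\HMod_g,M)=\Ext^\bullet_G(LC,M),\qquad H_\bullet(\HMod_g,M)=\Tor_\bullet^G(LC,M) \]
for every $G$-module $M$, and $\pi^\ast$ and $\pi_\ast$ are induced by $C\to\uZ$.
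\end{prop}

\begin{proof}
By the proof of Lemma \ref{quotient}, a point of $X$ is a point of $\cZ_g^{\log}$ together with a marking of its dual graph. Let $\sigma\in P$ have underlying graph $\Gamma$. The marking of $\sigma$ lifts the gluing map to a map $Y_\Gamma\to X$. Its image $Y_\sigma$ consists of the points whose marked dual graph admits a morphism to $\sigma$. The map is injective because such a morphism is unique, and it is a closed embedding because $Y_\Gamma$ is compact.

These embeddings give a $G$-equivariant map $LC\to C_\bullet(X,\Z)$. To see that it is a quasi-isomorphism, we may use cellular chains, since the $Y_\sigma$ are subcomplexes of $X$. Filter both sides by the skeleta of $X$. An open cell $e$ contributes to the source the chains on the poset $\{\sigma : e\subset Y_\sigma\}$, and it contributes a copy of $\Z$ to the target. This poset is contractible, because the marked dual graph of the points of $e$ is an initial object.
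\end{proof}

\section{The Galois action and the transfer}\label{sec:galois}

\subsection{Symmetries of the diagram of strata}

We use the comparison theorem of Kato--Nakayama \cite[Theorem 0.2]{kn}. For a log scheme $S$ of finite type over $\C$ there is a natural morphism from the topos of $S^{\log}$ to the Kummer \'etale topos of $S$. The theorem says that it induces an isomorphism on cohomology with finite constant coefficients.

\begin{prop}\label{galois}
The groups $H_j(Y_\Gamma,\Z)$ are free of finite rank and vanish for $j>3g-3$, and $H_0(C)=\uZ$. Let $\Lambda=\Z/m$, with $m$ a prime power, and let $q\in\Lambda^\times$. In the derived category of functors from $\J$ to $\Lambda$-modules, $C\otimes\Lambda$ has an automorphism acting on $H_j$ as multiplication by $q^j$, for all $j$.
\end{prop}

\begin{proof}
Let $E$ be the set of edges of $\Gamma$. The space $Y_\Gamma$ is a principal $(S^1)^E$-bundle over the real oriented blow-up of $S_\Gamma$ along its boundary. It is therefore homotopy equivalent to its part over
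\[ S_\Gamma^\circ=\prod_v\M_{0,n(v)}. \]
This variety is the complement of an arrangement of rational hyperplanes in an affine space of dimension $3g-3-|E|$. Its log structure is given by the normal line bundles of the $|E|$ boundary branches containing it, with their zero sections. All line bundles on $S_\Gamma^\circ$ are trivial. So, as a log scheme over $\Q$, it is the product of the arrangement complement with $|E|$ copies of the standard log point, whose Kato--Nakayama space is a circle.

The integral cohomology ring of an arrangement complement is torsion-free, and is generated by the degree one classes of the defining affine functions \cite{brieskorn}. This gives the first assertion. It also shows that $H^\bullet(Y_\Gamma,\Lambda)$ is generated by degree one classes which, on $S_\Gamma^\circ$, are pulled back along $\Q$-morphisms to $\mathbf G_m$ or to the log point.

Now consider the diagram $\Gamma\mapsto S_\Gamma\otimes_\Q\C$. Push forward the constant sheaf $\Lambda$, in the derived sense, from its total Kummer \'etale topos to the topos of presheaves on $\J$. This gives a complex of presheaves $K$ whose value at $\Gamma$ computes the Kummer \'etale cohomology of $S_\Gamma\otimes_\Q\C$. The comparison morphism is natural, so $K\simeq\Hom(C,\Lambda)$ in the derived category of presheaves.

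A field automorphism $\gamma$ of $\C$ acts on the whole diagram, and hence on $K$. The first cohomology of $\mathbf G_m$ and of the log point is $\Lambda(-1)$, on which $\gamma$ acts by a unit $q$. Every unit occurs, because the cyclotomic character is surjective. Restriction to $S_\Gamma^\circ$ is an equivariant isomorphism of cohomology rings, so $\gamma$ acts on $H^j(K)$ by $q^j$. Finally, $\Lambda$ is self-injective and all homology groups are finite, so $C\otimes\Lambda\simeq\Hom_\Lambda(K,\Lambda)$. The dual of $\gamma$ is the required automorphism.
\end{proof}

\subsection{Splitting off degree zero}

We write $C_{\leq k}$, $C_{\geq k}$ and $C_{[a,b]}$ for the truncations of $C$ which retain the homology in the indicated degrees. There are exact triangles
\[ C_{[1,k]}\longrightarrow C_{\leq k}\longrightarrow\uZ\xrightarrow{\ \delta_k\ }C_{[1,k]}[1]. \]
An integer $N$ annihilates $\delta_k$ if and only if there is a morphism $\uZ\to C_{\leq k}$ whose composite with the augmentation is $N$.

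\begin{prop}\label{order}
The class $\delta_k$ is annihilated by $w_1w_2\cdots w_k$.
\end{prop}

\begin{proof}
The class lies in $B=\Hom_{D(\J)}(\uZ,C_{[1,k]}[1])$. This group is finitely generated, because $\J$ is finite and so $\uZ$ has a resolution by finitely generated projectives. It suffices to show that $w_1\cdots w_k\delta_k$ vanishes in $B/mB$ for every prime power $m$. Put $\Lambda=\Z/m$ and $A=C\otimes\Lambda$. The homology of $C$ is objectwise free, so truncation commutes with reduction modulo $m$. Hence $B/mB$ injects into $\Hom(\underline\Lambda,A_{[1,k]}[1])$, computed in the derived category of diagrams of $\Lambda$-modules, and we may work with $A$.

Let $1\leq j\leq k$ and $q_j\in\Lambda^\times$. Let $\phi$ be the automorphism of $A_{\leq j}$ which Proposition \ref{galois} attaches to $q_j$. In the triangle
\[ H_j(A)[j]\longrightarrow A_{\leq j}\longrightarrow A_{\leq j-1}, \]
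the composite of the first arrow with $\phi-q_j^j$ is zero. So $\phi-q_j^j$ factors through a morphism $A_{\leq j-1}\to A_{\leq j}$, which induces $1-q_j^j$ on $H_0$. Composing these morphisms for $j=1,\ldots,k$, we obtain a morphism $\underline\Lambda\to A_{\leq k}$ inducing $\prod_j(1-q_j^j)$ on $H_0$.

It follows that the reduction of $\delta_k$ is annihilated by the product of ideals $I_1\cdots I_k$, where $I_j\subset\Lambda$ is generated by the elements $1-q^j$ with $q\in\Lambda^\times$. Write $I_j=m_j\Lambda$ with $m_j$ dividing $m$. Then $q^j\equiv 1\pmod{m_j}$ for all $q$ prime to $m_j$. Thus $m_j$ divides $w_j$, which means that $w_j\in I_j$.
\end{proof}

\begin{lem}\label{dimension}
Let $g\geq3$ and let $p>g+1$ be prime. The orders of $\delta_{3g-3}$ and $\delta_{2g-4}$ have the same $p$-part.
\end{lem}

\begin{proof}
For a functor $\mathcal F$ on $\J$, filtering $|P|$ by skeleta gives a spectral sequence
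\[ E_1^{a,b}=\prod H^b\big(\mathrm{Stab}_G(\sigma_0\to\cdots\to\sigma_a),\mathcal F(\sigma_a)\big)\implies\Ext_\J^{a+b}(\uZ,\mathcal F). \]
The product runs over the finitely many orbits of nondegenerate $a$-simplices. The stabilizers are finite groups of automorphisms of graphs. They act faithfully on the first homology $\Z^g$, so they contain no element of order $p$. After localizing at $p$, it follows that $\Ext^n_\J(\uZ,\mathcal F)=0$ for $n>2g-3$.

Taking $\mathcal F=H_j(C)$ and $n=j+1$, we see that $\Hom(\uZ,C_{\geq 2g-3}[1])$ vanishes at $p$. Therefore the map
\[ \Hom(\uZ,C_{[1,3g-3]}[1])\longrightarrow\Hom(\uZ,C_{[1,2g-4]}[1]) \]
is injective at $p$. It takes $\delta_{3g-3}$ to $\delta_{2g-4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
(i) We may assume $k\geq1$. The homology of $LC_{\geq k}$ lies in degrees $\geq k$. Hence the map
\[ \Ext_G^k(LC_{\leq k-1},M)\longrightarrow\Ext_G^k(LC,M) \]
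is injective, and the corresponding map on $\Tor_k^G$ is surjective. By Proposition \ref{descent}, the kernel of $\pi^\ast$ and the cokernel of $\pi_\ast$ are thus those of the maps induced by $LC_{\leq k-1}\to\Z$. By Proposition \ref{order}, multiplication by $w_1\cdots w_{k-1}$ on $\Z$ factors through this morphism.

(ii) We have $C\simeq C_{\leq 3g-3}$. Let $N_g$ be the order of $\delta_{3g-3}$, which is finite by Proposition \ref{order}. Applying $L$, we get morphisms
\begin{equation}\label{section}
\Z\longrightarrow C_\bullet(X,\Z)\longrightarrow\Z
\end{equation}
in $D(\Z G)$, where the second is the augmentation and the composite is $N_g$. The first morphism induces $\pi_!$ and $\pi^!$.

Let $p>2g-3$ be prime. Since $g\geq3$, we have $p>g+1$. Moreover $p-1>2g-4$, so $p$ does not divide $w_1\cdots w_{2g-4}$. By Proposition \ref{order} and Lemma \ref{dimension}, $p$ does not divide $N_g$.
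\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{thicken}]
The fibration is classified by a map $B\to BG$, that is, by a principal $G$-bundle $\widetilde B\to B$. The homotopy pullback of $B\HMod_g$ to $B$ is $Q=\widetilde B\times_GX$. Over $Q$, the fibration is equivalent to the pullback of the universal $V_g$-bundle. Tensoring \eqref{section} with the complex of free modules $C_\bullet(\widetilde B,\Z)$ shows that $N_g[B]$ lifts to a homology class of $Q$. By Thom's theorem \cite{thom}, a nonzero multiple of this class is represented by a closed oriented smooth manifold. One of its components maps to $B$ with nonzero degree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{highdim}]
We have $W\cong\partial(V_g\times D^{n-2})$. Applying this construction fiberwise factors $B\HMod_g\to BG$ through $B\Diff(W)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torelli}]
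Let $\mathcal T$ be the kernel of $G\to\GL_g(\Z)$, and let $\mathcal L=\pi^{-1}(\mathcal T)$. Bestvina--Bux--Margalit \cite{bbm} proved that $\mathcal T$ has cohomological dimension $2g-4$ and that $H_{2g-4}(\mathcal T,\Z)$ is not finitely generated. This top homology group is free abelian, so it has infinite rank. Theorem \ref{mainthm} with $M=\Q[\GL_g(\Z)]$ shows that $H_{2g-4}(\mathcal L,\Q)$ is infinite-dimensional.

The group $\mathcal L$ acts trivially on $H_1(V_g,\Z)$, and hence on its dual, which is the kernel of $H_1(\Sigma_g,\Z)\to H_1(V_g,\Z)$. So $\mathcal L/\mathcal{HI}_g$ is a subgroup of $\Z^{g^2}$. If $H_k(\mathcal{HI}_g,\Q)$ were finite-dimensional for all $k\leq 2g-4$, then so would be $H_{2g-4}(\mathcal L,\Q)$, by the Hochschild--Serre spectral sequence.
\end{proof}

\section{Torsion elements and configuration spaces}

In this section we prove Theorem \ref{sharp}. The obstruction comes from the small homotopy dimension of configuration spaces of the plane, a fact which is exploited in a similar way in Vassiliev's work on the complexity of root finding \cite{vassiliev}.

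Let $p<g$. Consider the graph with two vertices $u$ and $v$, with edges $e_i$ from $u$ to $v$ for $i\in\Z/p$, and with $g-p+1\geq2$ loops at $u$. Identify its fundamental group at $u$ with $F_g$. Let $t\in\mathrm{Aut}(F_g)$ be induced by sending $e_i$ to $e_{i+1}$ and fixing the loops. It acts nontrivially on homology, so it generates a subgroup $A\subset G$ of order $p$.

\begin{lem}\label{conf}
The map $H^k(A,\F_p)\to H^k(\pi^{-1}(A),\F_p)$ is zero for all $k\geq p$.
\end{lem}

\begin{proof}
Let $a,b\in F_g$ be two of the loops, and let $c_i=e_ie_{i+1}^{-1}$. Then $t$ fixes $a$ and $b$ and permutes the $c_i$ cyclically.

Schottky uniformization assigns to a point of $T_g$ a discrete faithful representation $\rho:F_g\to\mathrm{PSL}_2(\C)$, up to conjugacy, in which all nontrivial elements are loxodromic. This assignment is continuous, and it is equivariant with respect to $\pi$ \cite{maskit}. The elements $a,a^{-1},b,c_0,\ldots,c_{p-1}$ are distinct and none is a proper power, so their images under $\rho$ have distinct attracting fixed points. There is a unique conjugate of $\rho$ for which the first three of these points are $\infty$, $0$ and $1$. The remaining ones define a point of the space $\Conf_p(\C)$ of $p$ distinct ordered points of $\C$.

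If $\rho$ is normalized in this way, then so is $\rho\circ t$, and its configuration is the cyclic shift of that of $\rho$. We have therefore constructed a map $T_g\to\Conf_p(\C)$ which is equivariant with respect to $\pi^{-1}(A)\to A$. Passing to homotopy quotients gives a factorization
\[ B\pi^{-1}(A)\longrightarrow\Conf_p(\C)/A\longrightarrow BA. \]
Splitting off the barycenter exhibits the middle space as the product of $\C$ and a smooth affine variety of dimension $p-1$. It has no cohomology in degrees $\geq p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(i)]
Let $M$ be coinduced from the trivial $A$-module $\F_p$. As an $\HMod_g$-module, $M$ is coinduced from $\pi^{-1}(A)$. By Shapiro's lemma, $\pi^\ast$ is the map of Lemma \ref{conf}. It is zero in degree $p$, while $H^p(A,\F_p)\neq0$.
\end{proof}

For constant coefficients we use a theorem of Quillen \cite[Theorem 14.1]{quillen}. Let $K$ be a virtually torsion-free group acting properly and cocompactly on a contractible simplicial complex. Consider the restriction map
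\[ H^\bullet(K,\F_p)\longrightarrow\lim_E H^\bullet(E,\F_p), \]
where the limit is over the elementary abelian $p$-subgroups of $K$, with inclusions and conjugations as morphisms. Then every element of the kernel is nilpotent, and every element of the target has a power in the image. The theorem applies to $G$, acting on $|P|$, and to $\HMod_g$, acting on $\cH^0$.

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
Let $f:G\to\{0,1\}$ be the indicator function of the set of conjugates of nontrivial elements of $A$. By Lemma \ref{conf}, the map $\pi^{-1}(A)\to A$ has no section. So $f$ vanishes on $\pi(E')$ for every elementary abelian $p$-subgroup $E'\subset\HMod_g$.

Choose $r$ such that every elementary abelian $p$-subgroup $E\subset G$ has order at most $p^r$. The support of $f|_E$ is a disjoint union of sets $E_0\setminus\{1\}$, with $E_0$ of order $p$. An irreducible character of $E$ sums to $p-1$ or to $-1$ over each such set. Hence $p^rf|_E$ is the character of a virtual complex representation $\xi_E$. As $f$ is a class function, the mod $p$ Chern classes of the $\xi_E$ are compatible with inclusions and conjugations.

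We have $\xi_A=p^{r-1}(p-\mathrm{reg})$, where $\mathrm{reg}$ is the regular representation. If $y$ generates $H^2(A,\F_p)$, then $\mathrm{reg}$ has total Chern class $1-y^{p-1}$. With $m=(p-1)p^{r-1}$, we get $c(\xi_A)=(1-y^m)^{-1}$, and so $c_m(\xi_A)=y^m$.

By Quillen's theorem for $G$, some power of the family $(c_m(\xi_E))_E$ comes from a class $x\in H^\bullet(G,\F_p)$ of even degree. The restriction of $x$ to $A$ is a power of $y$, so $x$ is not nilpotent. On the other hand, $\pi^\ast x$ restricts to zero on every $E'$, since $\xi_{\pi(E')}=0$. By Quillen's theorem for $\HMod_g$, the class $\pi^\ast x$ is nilpotent. After replacing $x$ by a power we have $\pi^\ast x=0$, which proves the claim for $\F_p$.

In degrees above $4g-5$, the integral cohomology groups of $G$ and $\HMod_g$ are finite, and by transfer they are annihilated by a fixed integer. In these degrees the Bockstein spectral sequence of $G$ therefore degenerates at a fixed page. Its differentials are derivations, so taking the $p$th power of an even class makes it survive one page longer. Thus some power of $x$ is the reduction of an integral class $z$ of degree above $4g-5$, and we may take $z$ to be $p$-primary. The class $\pi^\ast z$ reduces to zero modulo $p$, so $\pi^\ast z=pz'$ with $z'$ also $p$-primary. For large $n$ we obtain $\pi^\ast(z^n)=p^n(z')^n=0$. But $z^n\neq0$, since its reduction is a power of $x$.
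\end{proof}

\section{The remaining primes}\label{sec:remaining}

Let $g\geq 3$. We have shown that $\pi^\ast$ is injective for all $\Z_{(p)}G$-modules if $p>2g-3$, and that it is not if $p<g$. For most of the primes in between, the possible failure is small.

\begin{prop}
Suppose that $g+1<p\leq2g-3$, and let $M$ be a $\Z_{(p)}G$-module. Then the kernel of $\pi^\ast$ is annihilated by $p$, and it is concentrated in degrees $p\leq k\leq2g-3$.
\end{prop}

\begin{proof}
The only multiple of $p-1$ between $1$ and $2g-4$ is $p-1$ itself, and $p^2$ does not divide $w_{p-1}$. By Proposition \ref{order} and Lemma \ref{dimension}, $p^2$ does not divide $N_g$. The lower bound on $k$ is Theorem \ref{mainthm}(i). The upper bound holds because $G$ acts on the contractible $(2g-3)$-dimensional complex $|P|$ with stabilizers of order prime to $p$.
\end{proof}

For $p>g+1$ the group $G$ has no elements of order $p$, so the argument of the previous section cannot detect such a kernel.

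\begin{question}
Is $\pi^\ast$ injective for all $\Z_{(p)}[\Out(F_g)]$-modules whenever $p\geq g$?
\end{question}

\end{document}
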